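\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[margin=0.9in]{geometry}
\usepackage[hidelinks]{hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\B}{\mathcal B}
\newcommand{\A}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\ot}{\otimes}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\numberwithin{equation}{section}

\title[Fusion models and local dimensions]{Unitary Yang--Baxter Operators:\\ Fusion Models and Local Dimensions}
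\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 16T25; Secondary 18M20, 20F36}
\keywords{Yang--Baxter operators, braid group representations, braided fusion categories, localization, Hecke algebras}

\begin{document}

\begin{abstract}
Weakly integral unitary braided fusion categories are known to produce
unitary Yang--Baxter operators. We prove a converse that starts from an
arbitrary matrix solution. Every unitary Yang--Baxter operator localizes an
object of such a category, once the braidings between the simple summands of
that object are multiplied by phases. The Rowell--Wang conjectures on braid
images thereby reduce to the Property F conjecture.

We then show that the quaternionic Hecke class associated with $SU(3)_3$
occurs in local dimension $d$ if and only if $4$ divides $d$. This completes
Lechner's classification of unitary solutions with two eigenvalues. Finally,
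an explicit operator in dimension $5$ disproves the classification conjecture
of Galindo and Rowell.
\end{abstract}

\maketitle

\section{Introduction}

A unitary Yang--Baxter operator (YBO) on a Hilbert space $V$ of finite
dimension $d$ is a unitary $R\in\End(V\ot V)$ whose local copies $R_i$
satisfy the braid relations. It defines representations $\rho_{R,n}$ of the
braid groups $\B_n$ on $V^{\ot n}$. Following Lechner \cite{Lec}, we write
$R\sim S$ if $\rho_{R,n}\cong\rho_{S,n}$ for all $n$. Following Rowell and
Wang \cite{RW}, we say that $R$ \emph{localizes} a sequence of braid group
representations if, for all $n$, the $n$-th one has the same kernel in
$\C\B_n$ as $\rho_{R,n}$.

Galindo and Rowell \cite{GR} constructed three families of unitary YBOs from
finite metric groups. The smallest member $R_{\mathrm Q}$ of their third
family has $d=4$ and localizes the vector object of $SU(3)_3$. Galindo
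\cite{Gal} has since constructed a unitary localization of every nonzero
object $X$ of a unitary braided fusion category with
$\operatorname{FPdim}(X)^2\in\Z$. For $SU(3)_3$ his construction has $d=48$.
These results begin with a fusion category, as does the work on the converse
half of the localization conjecture; see \cite[Theorem~4.5]{RW} and
\cite{Gal}. For arbitrary unitary YBOs there are the following two
conjectures.

\begin{conj}[{\cite[Conjecture~1.1]{GR}}]\label{conj:gen}
Up to a unit scalar and a local unitary change of basis, each unitary YBO is
generated, in the sense of \cite[Definition~6.1]{GR}, by monomial solutions,
group-type solutions and solutions from twisted group-algebra towers.
\end{conj}

\begin{conj}[{\cite[Conjecture~1.1]{GR14}, \cite[Conjecture~3.1]{RW}}]
\label{conj:im}
Let $R$ be a unitary YBO.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The groups $\rho_{R,n}(\B_n)$ are virtually abelian.
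\item If $R$ has finite order, they are finite modulo scalars.
\end{enumerate}
\end{conj}

Our first result attaches a fusion category to every unitary YBO. Let
$X=X_1\oplus\dots\oplus X_m$ be a sum of simple objects, not necessarily
distinct, in a unitary braided fusion category. For phases
$\zeta_{ij}\in\mathrm U(1)$, the unitary
\[
 c^\zeta=\bigoplus_{i,j}\zeta_{ij}\,c_{X_i,X_j}\in\End(X\ot X)
\]
satisfies the braid relation. Let $\rho^\zeta_n:\C\B_n\to\End(X^{\ot n})$ be
the resulting representations.

\begin{theorem}\label{thm:A}
For every unitary YBO $R$ there are a weakly integral unitary braided fusion
category $\cC$, simple objects $X_1,\dots,X_m$ of $\cC$, phases $\zeta_{ij}$
and numbers $k_i>0$ such that, with $k=\bigoplus_ik_i\,\mathrm{id}_{X_i}$,
\begin{equation}\label{eq:char}
 \Tr\rho_{R,n}(\xi)=\Tr_\cC\bigl(k^{\ot n}\rho^\zeta_n(\xi)\bigr)
 \qquad(n\ge1,\ \xi\in\B_n).
\end{equation}
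In particular, $R$ localizes $(\rho^\zeta_n)$.
\end{theorem}

The main step, Theorem~\ref{thm:finite}, is a finiteness theorem for finitely
generated unitary braided tensor categories. Theorem~\ref{thm:A} shows that
the phases $\zeta_{ij}$ are the only source of continuous families of
braid-image algebras, such as the dimension-$8$ families of \cite{GR}. It
also shows that Conjecture~\ref{conj:im} follows from the Property F
conjecture \cite{NR} for unitary weakly integral categories, and that part
(b) is equivalent to it. We do not prove that conjecture.

Our second result concerns local dimensions. For $q\neq\pm1$, let
$[q,\eta,d]$ denote the set of unitary YBOs in dimension $d$ with spectrum
$\{-1,q\}$ and with $(-1)$-eigenspace of dimension $\eta d^2$. Lechner
\cite{Lec} proved that this set is empty or a single $\sim$-class. He decided
which case occurs except for the family $[e^{\pi\ii/3},1/2,d]$, with $d>2$
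even, and its scalar multiples. The operator $R_{\mathrm Q}$ settles $d=4$
\cite[Theorem~13.3]{GR}. We settle every $d$.

\begin{theorem}\label{thm:B}
The class $[e^{\pi\ii/3},1/2,d]$ is nonempty if and only if $4\mid d$.
\end{theorem}

Our third result shows that the categories in Theorem~\ref{thm:A} cannot be
replaced by the three sources of Conjecture~\ref{conj:gen}, even if local
equivalence is weakened to $\sim$.

\begin{theorem}\label{thm:C}
There is a unitary YBO $R$ of finite order on $\C^5$ such that no unit scalar
multiple of $R$ is $\sim$-equivalent to a generated operator. Hence
Conjecture~\ref{conj:gen} is false.
\end{theorem}

Section~\ref{sec:tangles} constructs a braided tensor category from a unitary
YBO. Section~\ref{sec:finite} proves the finiteness theorem, and
Section~\ref{sec:models} deduces Theorem~\ref{thm:A} and its consequences.
Sections~\ref{sec:quat} and~\ref{sec:five} prove Theorems~\ref{thm:B}
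and~\ref{thm:C}. From the earlier sections they use only
Lemma~\ref{lem:ptr}. Section~\ref{sec:end} lists what remains open.

\section{Partial traces and the tangle category}\label{sec:tangles}

A \emph{unitary braided tensor category} is a semisimple rigid $C^*$-tensor
category with simple unit and unitary braiding $c$. It may have infinitely
many simple objects. It has a canonical positive spherical trace $\Tr$,
dimensions $d_Y$ and twists $\theta_Y$ \cite{LR}. For matrices and morphisms
alike, $\tr$ denotes the normalized trace, $\|x\|_2^2=\tr(x^*x)$, and $\|x\|$
is the operator norm.

\subsection{A growth estimate}

Let $\A_1\subset\A_2\subset\cdots$ be finite-dimensional $C^*$-algebras with
compatible faithful tracial states and trace-preserving conditional
expectations $E_n:\A_{n+1}\to\A_n$. Let $r_n\in\A_{n+1}$ be unitaries
satisfying the braid relations. The next lemma is a quantitative form of the
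amenability of unitarily braided categories \cite{LR}, in the spirit of the
analysis of statistics in \cite{DHR}.

\begin{lemma}\label{lem:growth}
If $\|E_n(r_n)\|\le\kappa$ for all $n$, then
\[
 \dim\A_n\ge\prod_{j=1}^n\frac{j}{1+(j-1)\kappa^2}.
\]
\end{lemma}

\begin{proof}
Put $u_i=r_ir_{i+1}\cdots r_n$ for $i\le n$, and $u_{n+1}=1$. For $i<j$ the
braid relations give $u_j^*u_i=u_ir_{n-1}^{-1}\cdots r_{j-1}^{-1}$. This word
contains $r_n$ exactly once, so $\|E_n(u_j^*u_i)\|\le\kappa$ whenever
$i\ne j$.

Define lists of $n!$ unitaries in $\A_n$ by $\mathcal W_1=(1)$ and
$\mathcal W_{n+1}=(u_iw:i\le n+1,\ w\in\mathcal W_n)$. Put
$s_n=\sum_{w\in\mathcal W_n}w\ot\bar w\in\A_n\ot\overline{\A_n}$. Applying
$E_n\ot\overline{E_n}$ to $s_{n+1}^*s_{n+1}$ gives
\[
 \|s_{n+1}\|_2^2\le(n+1)(1+n\kappa^2)\|s_n\|_2^2.
\]
The Gram matrix $G$ of $\mathcal W_n$ satisfies $\Tr G=n!$ and
$\Tr G^2=\|s_n\|_2^2$. Its rank is at least $(\Tr G)^2/\Tr G^2$.
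\end{proof}

\subsection{The partial trace}

Let $R$ be a unitary YBO. Call $x\in\End(V)$ \emph{natural} for $R$ if
\[
 R(x\ot I)=(I\ot x)R,\qquad R(I\ot x)=(x\ot I)R.
\]
The natural operators form a $*$-algebra. Put $T_R=\Tr_2R$. The following
lemma is essentially due to Conti and Lechner \cite{CL}. We give a direct
proof because the same averaging is needed in
Proposition~\ref{prop:tangles}.

\begin{lemma}\label{lem:ptr}
The operator $T_R$ equals $\Tr_1R$ and is natural, normal and invertible. Its
eigenspaces satisfy $R(V_a\ot V_b)=V_b\ot V_a$. On $V^{\ot(n+1)}$ and
$V^{\ot3}$, respectively,
\[
 \Tr(R_1\cdots R_n)=\Tr(T_R^n),\qquad \Tr(R_1^*R_2)=\Tr(T_R^*T_R).
\]
\end{lemma}

\begin{proof}
Let $\phi_l=d^{-1}\Tr_lR$. For $2\le j\le N+1$ put
\[
 b_j=(R_{j-1}\cdots R_2)R_1(R_{j-1}\cdots R_2)^{-1},
\]
and let $\bar b$ be the mean of these operators. The conditional expectation
of each $b_j$ onto the first tensor factor is $\phi_2$. For $i\ne j$, the
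braid $b_i^{-1}b_j$ is conjugate to $R_1^{-1}R_2$, whose normalized trace is
$\tr(\phi_1^*\phi_2)$. Hence, as $N\to\infty$,
\[
 0\le\|\bar b-\phi_2\ot I\|_2^2=\|\bar b\|_2^2-\|\phi_2\|_2^2
 \longrightarrow\tr(\phi_1^*\phi_2)-\|\phi_2\|_2^2.
\]
Conjugating $R$ by the flip exchanges $\phi_1$ and $\phi_2$. Adding the two
inequalities gives $\|\phi_1-\phi_2\|_2^2\le0$. Thus $\phi_1=\phi_2$ and
$\|\bar b-\phi_2\ot I\|_2\to0$.

Conjugation by $R_1^{\pm1}\cdots R_{N+1}^{\pm1}$ sends $\bar b\ot I$ to
$I\ot\bar b$. In the limit,
$R^{\pm1}(\phi_2\ot I)R^{\mp1}=I\ot\phi_2$, so $T_R$ is natural. For natural
$x$,
\[
 xT_R=\Tr_2(R(I\ot x))=\Tr_2((I\ot x)R)=T_Rx.
\]
Taking $x=T_R^*$ proves normality. The statement on eigenspaces and the two
trace formulas follow.

If $V_0=\ker T_R$ were nonzero, then $R$ would restrict to a unitary YBO on
$V_0$ with zero partial trace. Lemma~\ref{lem:growth} would give
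$(\dim V_0)^{2n}\ge n!$ for all $n$, which is impossible.
\end{proof}

\subsection{Colored tangles}

Multiplying the blocks $R|_{V_a\ot V_a}$ by phases preserves the braid
relation. We may therefore arrange that $T_R$ acts on each $V_a$ by a number
$k_a>0$. For a word $\mathbf a=a_1\cdots a_n$ in the colors, put
$V_{\mathbf a}=V_{a_1}\ot\cdots\ot V_{a_n}$ and
$k_{\mathbf a}=k_{a_1}\cdots k_{a_n}$.

\begin{prop}\label{prop:tangles}
With this normalization, there is a unitary braided tensor category $\cU$
generated by objects $Y_a$ such that, for every word $\mathbf a$:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Tr(\xi\,|\,V_{\mathbf a})=k_{\mathbf a}\Tr(\xi\,|\,Y_{\mathbf a})$
for each braid $\xi$ preserving the coloring $\mathbf a$;
\item $k_{\mathbf a}d_Z\in\Z$ for each subobject $Z$ of $Y_{\mathbf a}$.
\end{enumerate}
\end{prop}

\begin{proof}
As in \cite{Tur}, Markov's theorem shows that
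$\mathcal I(\hat\xi)=k_{\mathbf a}^{-1}\Tr(\xi\,|\,V_{\mathbf a})$ is an
invariant of colored oriented links. It is multiplicative on split unions and
positive on unknots. Consider the linear ribbon category of colored oriented
tangles, with each split link replaced by its invariant. Reflection in a
horizontal plane, with reversal of orientations, defines an antilinear
involution $*$ for which the crossings are unitary. Let $\mathcal I(f)$
denote the invariant of the closure of an endomorphism $f$.

We first construct a $*$-homomorphism $F$ from the endomorphisms of the
upward word $\mathbf a$ to $\End(V_{\mathbf a})$ such that
\begin{equation}\label{eq:F}
 \Tr F(f)=k_{\mathbf a}\,\mathcal I(f).
\end{equation}
By Alexander's theorem for tangles, $f$ is obtained from a linear combination
$x$ of braids on a word $\mathbf{ab}$ by closing the strands $\mathbf b$ to
the right. One word $\mathbf b$ serves for all terms, since an unused strand
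closes to a nonzero scalar. Similarly, $f$ is the left closure of some $x'$
on a word $\mathbf b'\mathbf a$. Let braids act through $R$, and put
\[
 F_r=k_{\mathbf b}^{-1}\Tr_{V_{\mathbf b}}(x),\qquad
 F_l=k_{\mathbf b'}^{-1}\Tr_{V_{\mathbf b'}}(x').
\]
Give $\End(V_{\mathbf a})$ the inner product
$\langle u,v\rangle=k_{\mathbf a}^{-1}\Tr(u^*v)$, with norm $|\cdot|$. Extend
it to additional tensor factors by their normalized traces. Closing
$(x'^*\ot1)(1\ot x)$ on $\mathbf b'\mathbf{ab}$ gives
$\langle F_l,F_r\rangle=\mathcal I(f^*f)$.

Let $\delta=\dim V_{\mathbf b}/k_{\mathbf b}$, the value of the
$\mathbf b$-colored unlink. On $\mathbf a\mathbf b^N$ define $x_t$ as
follows: bring the $t$-th copy of $\mathbf b$ next to $\mathbf a$, passing in
front of the earlier copies, then apply $x$, then return it. Put
$\bar x=\frac\delta N\sum_tx_t$. Its conditional expectation onto
$\End(V_{\mathbf a})$ is $F_r$.

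For $s\ne t$, closing all copies of $\mathbf b$ in $x_s^*x_t$ gives
$\delta^{N-2}f^*f$. Indeed, close them from right to left. Each of the two
copies in use lies in front of the earlier ones and can be pulled off them.
Hence
\[
 0\le|\bar x-F_r\ot I|^2\longrightarrow\mathcal I(f^*f)-|F_r|^2.
\]
In the same way $|F_l|^2\le\mathcal I(f^*f)$, and therefore
$|F_l-F_r|^2\le0$. Thus $F(f):=F_r=F_l$ is independent of all choices, and
$|\bar x-F(f)\ot I|\to0$. The map $F$ is linear, preserves $*$ and satisfies
\eqref{eq:F}.

If $g$ is the right closure of $y$ on $\mathbf{ab}$, the same isotopy shows
that $\delta^2y_sx_t$ has conditional expectation $F(gf)$ for $s\ne t$. The
operators $\bar x,\bar y$ are uniformly bounded, so passing to the limit in
$\bar y\bar x$ gives $F(gf)=F(g)F(f)$.

By \eqref{eq:F}, the form $\mathcal I(g^*f)$ on endomorphisms of $\mathbf a$
is positive semidefinite of finite rank. Bending and braiding endpoints
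identifies every nonzero morphism space with one of these and preserves the
form. The null morphisms form a tensor $*$-ideal. Let $\cU$ be the quotient,
completed under direct sums and subobjects. It is a unitary braided tensor
category. Caps are adjoint to cups, and left and right closures agree, so
$\mathcal I$ is the canonical trace. This gives (i). For (ii), apply
\eqref{eq:F} to the projection onto $Z$.
\end{proof}

\section{Finiteness for unitary braided tensor categories}\label{sec:finite}

An object is \emph{transparent} if its monodromy $c_{W,Y}c_{Y,W}$ with every
object is the identity. A \emph{boson} is a transparent simple object with
twist $1$. In this section $\cU$ is a unitary braided tensor category
generated by simple objects $X_1,\dots,X_m$, and $\one$ is its only boson.
Put
\[
 s(Y,W)=\tr(c_{W,Y}c_{Y,W}),\qquad t_i(Y)=s(Y,X_i),\qquad
 A=\bigotimes_iX_i\ot\bar X_i,\qquad d_i=d_{X_i}.
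\]
The function $s$ is symmetric, and it equals $1$ exactly when the monodromy
is trivial. For simple $Y$, the function $s(Y,-)$ is multiplicative and sends
duals to complex conjugates. Hence $s(Y,A)=\prod_i|t_i(Y)|^2$. This equals
$1$ if $Y$ is invertible.

Twists of transparent simple objects are signs, and they multiply under
tensor products. Thus there is at most one transparent simple object
$f\ne\one$. It is invertible and satisfies $\theta_{f\ot Y}=-\theta_Y$, so
$f\ot Y\not\cong Y$. Consequently,
\begin{equation}\label{eq:nontransp}
 \text{for simple $Y$, no simple summand $Z\neq\one$ of $Y\ot\bar Y$ is
 transparent.}
\end{equation}
In particular, a simple object $Y$ with $|t_i(Y)|=1$ for all $i$ is
invertible.

\subsection{A gap for monodromies}

We make the last statement uniform. The argument is modeled on the commutator
estimate in the classical proof of Jordan's theorem on finite linear groups.

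\begin{lemma}\label{lem:gap}
There is $\lambda<1$ such that $s(Y,A)\le\lambda$ for every noninvertible
simple object $Y$.
\end{lemma}

\begin{proof}
Write $t_j=t_j(Y)$, and let $M_j$ be the monodromy on $Y\ot X_j$. Then
$\|M_j-t_j\|_2^2=1-|t_j|^2$. Let $\epsilon^2>0$ be the largest of these
numbers, attained at the index $i$.

A simple summand $W$ of $Y\ot X_j$ has $d_W\ge d_Y/d_j$, because
$Y\subset W\ot\bar X_j$. Every nonzero projection in $\End(Y\ot X_j)$
therefore has normalized trace at least $d_j^{-2}$. It follows that
$\|M_j-t_j\|\le d_j\epsilon$.

On $Y\ot X_i\ot X_j$ consider the pure braids
\[
 M=\sigma_1^2=M_i\ot1,\qquad K_j=\sigma_2^2,\qquad
 L_j=\sigma_2^{-1}\sigma_1^2\sigma_2.
\]
The operator $L_j$ is unitarily conjugate to $M_j\ot1$, and $M$ commutes with
$K_jL_j$. Hence $t_j[M,K_j]=[M-t_i,\,K_j(t_j-L_j)]$, and so
\begin{equation}\label{eq:upper}
 (1-\epsilon^2)\,\|[M,K_j]\|_2^2\le4d_j^2\epsilon^4.
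\end{equation}

For a lower bound, use the Frobenius isomorphism
$\End(Y\ot X_i)\cong\Hom(\bar Y\ot Y,X_i\ot\bar X_i)$. It gives an orthogonal
decomposition $M_i=\sum_ZM_Z$ over the isomorphism classes of simple summands
$Z$ of $X_i\ot\bar X_i$, with $M_\one=t_i$. Closing the third strand of
$K_j^*(x\ot1)K_j$ produces an $X_j$-loop encircling both $X_i$-legs of $x$.
After division by $d_j$, this loop multiplies $M_Z$ by $s(Z,X_j)$ or its
conjugate. Therefore
\[
 \|[M,K_j]\|_2^2=2-2\re\tr(M^*K_j^*MK_j)
 =\sum_Z2\bigl(1-\re s(Z,X_j)\bigr)\|M_Z\|_2^2.
\]
The objects $X_l\ot\bar X_l$ have only finitely many simple summands
$Z\ne\one$. By \eqref{eq:nontransp} there is $\delta>0$, independent of $Y$,
such that $\sum_j2(1-\re s(Z,X_j))\ge\delta$ for all of them. Thus
$\sum_j\|[M,K_j]\|_2^2\ge\delta\epsilon^2$.

With $D=4\sum_jd_j^2$, inequality \eqref{eq:upper} now gives
$\delta(1-\epsilon^2)\le D\epsilon^2$. Hence
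$s(Y,A)\le1-\epsilon^2\le D/(D+\delta)$.
\end{proof}

\subsection{The finiteness theorem}

Let $\cU_0$ be the tensor subcategory generated by $A$.

\begin{theorem}\label{thm:finite}
The category $\cU_0$ has finitely many simple objects. Moreover, there is
$N\ge1$ such that each $X_i^{\ot N}$ contains an invertible object $g_i$.
\end{theorem}

\begin{proof}
For an object $W$, let $\iota(W)$ be the fraction of $d_W$ contributed by
invertible summands. Decomposing $W$ and applying Lemma~\ref{lem:gap} gives
\begin{equation}\label{eq:sandwich}
 \iota(W)\le s(W,A^{\ot l})\le\iota(W)+\lambda^l.
\end{equation}
Put $p_n=\iota(A^{\ot n})$. By symmetry of $s$,
\[
 p_l\le s(A^{\ot l},A^{\ot n})\le p_n+\lambda^l\qquad(l,n\ge1).
\]
On the other hand, $p_l\ge\prod_id_i^{-2l}\dim\End(X_i^{\ot l})$.
Lemma~\ref{lem:growth} with $\kappa=1/d_i$ shows that $p_l^{1/l}\to1$. Choose
$l$ with $p:=p_l-\lambda^l>0$. Then $p_n\ge p$ for all $n$.

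Let $\mu_n(Y)=[A^{\ot n}:Y]\,d_Y/d_A^n$, and fix $n$ with $\lambda^n<p/2$. By
simultaneous approximation there is $N\ge1$ such that
$\re t_i(Y)^N\ge\frac12|t_i(Y)|^N$ for all $i$ and all $Y$ in the finite
support of $\mu_n$. Then
\[
 s(X_i^{\ot N},A^{\ot n})=\sum_Y\mu_n(Y)\,t_i(Y)^N\ge p/2.
\]
By \eqref{eq:sandwich}, $X_i^{\ot N}$ has an invertible summand $g_i$.

Let $\Gamma$ be the group of invertible objects of $\cU_0$. The monodromy of
$\gamma\in\Gamma$ with $g_i$ is $t_i(\gamma)^N$. It is also trivial, because
the invertible object $g_i$ has trivial monodromy with $A$. Thus the
homomorphism $\gamma\mapsto(t_i(\gamma))_i$ has finite image. Its kernel
consists of transparent objects and has order at most $2$. Hence $\Gamma$ is
finite.

Finally, $\mu_n$ is the distribution after $n$ steps, starting at $\one$, of
the irreducible Markov chain on the simple objects of $\cU_0$ with transition
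probabilities $[A\ot Y:Y']\,d_{Y'}/(d_Ad_Y)$. The measure $Y\mapsto d_Y^2$ is
invariant. If $\cU_0$ had infinitely many simple objects, this measure would
be infinite and the chain would not be positive recurrent. Then
$\mu_n(Y)\to0$ for each $Y$, contradicting $\mu_n(\Gamma)=p_n\ge p$.
\end{proof}

\section{Fusion models and braid images}\label{sec:models}

We use M\"uger's crossed product \cite[Sections~3--4]{Mug}, which rests on
\cite{DR} and requires no finiteness assumption. Let $\cS$ be a tensor
subcategory of a unitary braided tensor category $\cU$, generated by bosons.
There are a unitary braided tensor category $\cU\rtimes\cS$ and a
trace-preserving braided unitary tensor functor $G:\cU\to\cU\rtimes\cS$ with
the following properties.
\begin{enumerate}[label=(M\arabic*)]
\item Every object is a summand of some $G(Y)$, and $G$ sends the objects of
$\cS$ to multiples of $\one$.
\item $\dim\Hom(GY,GY')=\sum_Sd_S\dim\Hom(S\ot Y,Y')$, where $S$ runs over
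the simple objects of $\cS$.
\item For simple $Y$, the simple summands of $G(Y)$ have equal dimensions.
They have twist $\theta_Y$ and are transparent only if $Y$ is.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The normalization preceding Proposition~\ref{prop:tangles} can be absorbed
into the phases $\zeta_{ij}$, so we assume it. Let $\cU'$ be the crossed
product of $\cU$ by the subcategory generated by all its bosons. By (M1) and
(M3), its only boson is $\one$. Decompose the images of the $Y_a$ into simple
objects $X_1',\dots,X_m'$, and put $k_i=k_a$ when $X_i'$ comes from $Y_a$.
Theorem~\ref{thm:finite} applies to $\cU'$ and gives invertible objects
$g_i\subset X_i'^{\ot N}$.

Put $\chi_{ij}=t_j(g_i)$. The monodromy of $g_i$ with $g_j$ equals both
$\chi_{ij}^N$ and $\chi_{ji}^N$. After replacing $g_i$ by $g_i^{\ot N}$ and
$N$ by $N^2$, we may assume $\chi_{ij}=\chi_{ji}$. Choose
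$\zeta_{ij}=\zeta_{ji}$ with $\zeta_{ij}^{2N}=\chi_{ij}$.

Let $\mathcal P$ be the category of finite-dimensional $\Z^m$-graded Hilbert
spaces, braided by the bicharacter $(e_i,e_j)\mapsto\zeta_{ij}^{-1}$. Let
$\cU''\subset\cU'\boxtimes\mathcal P$ be generated by the objects
$X_i'\boxtimes e_i$. The invertible objects $g_i\boxtimes(Ne_i)$ are
transparent in $\cU''$, so their squares are bosons. Let $\cS$ be generated
by these squares, and put $\cC=\cU''\rtimes\cS$.

The category $\cU''$ is $\Z^m$-graded, and its neutral component is the
fusion category $\cU'_0$. If $Y,Y'$ are simple objects of the same degree,
then $Y'\subset Y\ot Z$ for some simple $Z\in\cU'_0$. Hence each component
has finitely many simple objects. The degrees occurring in $\cS$ form the
finite-index subgroup $2N\Z^m$, so $\cC$ is a fusion category by (M1).

The image $X_i$ of $X_i'\boxtimes e_i$ is simple by (M2). The phases in
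$c^\zeta$ cancel the braiding of $\mathcal P$. Summing
Proposition~\ref{prop:tangles}(i) over the colorings preserved by $\xi$
therefore gives \eqref{eq:char}. Both sides of \eqref{eq:char} are faithful
positive traces on the respective image algebras, so the two representations
have the same kernel.

It remains to prove weak integrality. By
Proposition~\ref{prop:tangles}(ii) and (M3), $k_i^nd_Z\in\Q$ for every simple
summand $Z$ of $X_i'^{\ot n}$. Taking $Z=X_i'$ and $Z=g_i$ gives
$d_{X_i}^N\in\Q$. Now $d_{X_i}^2$ is an eigenvalue of the fusion matrix of
$X_i\ot\bar X_i$, which is integral and positive semidefinite. Its Galois
conjugates are thus nonnegative real numbers with the same $N$-th power.
Hence $d_{X_i}^2\in\Z$.

For each simple $Z\in\cC$, the object $Z\ot\bar Z$ is a summand of a product
of objects $X_i\ot\bar X_i$. Summands of an object of integer dimension have
integer dimension, since a Frobenius--Perron dimension bounds the absolute
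values of its conjugates. Therefore $d_Z^2\in\Z$.
\end{proof}

The ``only if'' implications in the next corollary come from Galindo's
localization theorem; compare the introduction of \cite{Gal}.

\begin{cor}\label{cor:F}
Conjecture~\ref{conj:im}\textup{(a)} holds if and only if all objects of
weakly integral unitary braided fusion categories have virtually abelian
braid images. Conjecture~\ref{conj:im}\textup{(b)} holds if and only if all
these images are finite. Both statements hold for a given $R$ whenever the
category $\cC$ of Theorem~\ref{thm:A} is weakly group-theoretical.
\end{cor}

\begin{proof}
On $X_{i_1}\ot\cdots\ot X_{i_n}$, the actions of the pure braid group defined
by $c^\zeta$ and by $c$ differ by a character. Its values lie in the group
generated by the numbers $\zeta_{ij}\zeta_{ji}$. Thus virtual abelianness
passes from $c$ to $c^\zeta$, and hence to $R$. Monodromies in $\cC$ have
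finite order \cite[Corollary~8.18.2]{EGNO}. If $R$ has finite order, the
numbers $\zeta_{ij}\zeta_{ji}$ are therefore roots of unity, and finiteness
passes to $R$ as well. Weakly group-theoretical braided fusion categories
have finite braid images by \cite[Theorem~7.2]{GN}.

Conversely, let $X=\bigoplus X_i$ lie in a weakly integral unitary braided
fusion category $\cC$. The object $\bigoplus X_i\boxtimes X_i$ of
$\cC\boxtimes\cC$ has integer dimension. By \cite{Gal} it has a unitary
localization $R$, necessarily of finite order. For such $R$, finiteness
modulo scalars implies finiteness \cite[Lemma~8.3]{GR}. Each colored pure
braid representation $\rho$ of $X$ appears in this localization as
$\rho\ot\rho$. The image of $\rho$ is a finitely generated central extension
of the image of $\rho\ot\rho$ by a subgroup of $\{\pm1\}$. It is therefore
finite, or virtually abelian, whenever the latter is.
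\end{proof}

\begin{cor}\label{cor:rigid}
Let $R$ be a unitary YBO with no pair of eigenvalues $\lambda,-\lambda$. Then
a unit scalar multiple of $R$ localizes a simple object $X$ of a unitary
braided fusion category, with $d_X^2=|\tr R|^{-2}\in\Z$. In particular, $R$
has finite projective order. In each dimension, such operators form finitely
many $\sim$-classes up to unit scalars.
\end{cor}

\begin{proof}
If $m\ge2$ in Theorem~\ref{thm:A}, then $c^\zeta$ exchanges the summands
$X_1\ot X_2$ and $X_2\ot X_1$, so it has opposite eigenvalues. Thus $m=1$,
and \eqref{eq:char} gives $k_1=d/d_X$ and $\tr R=\zeta_{11}\theta_X/d_X$.

Normalize $R$ by $\tr R>0$. Its characters then depend only on $d$ and the
pair $(\cC,X)$. By Ocneanu rigidity \cite[Section~9.1]{EGNO} there are
countably many such pairs. The normalized operators in dimension $d$ form a
semialgebraic set, which has finitely many connected components. Each
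function $R\mapsto\Tr\rho_{R,n}(\xi)$ is continuous with countable image, and
so it is constant on each component.
\end{proof}

\section{Local dimensions of the quaternionic class}\label{sec:quat}

A tensor power can be rotated cyclically. We use this rotation to obtain an
object of the Drinfeld center of $SU(3)_3$ from each operator in the class
$[e^{\pi\ii/3},1/2,d]$. The multiplicities of that object will satisfy a
congruence modulo $2$.

\subsection{The category and its multiplicity spaces}

In this section $\cC=SU(3)_3$ and $\omega=e^{2\pi\ii/3}$. This modular
category is $\Z/3\Z$-graded. Its simple objects are $\one,g,g^2,y$ in degree
$0$, the objects $x_j=g^j\ot x$ for $j\in\Z/3\Z$ in degree $1$, and their
duals $\bar x_j$. Here $x$ is the vector object, and
\begin{gather*}
 d_g=1,\quad d_y=3,\quad d_x=2,\qquad
 \theta_g=1,\quad\theta_y=-1,\quad\theta_{x_j}=\omega^j\theta_x,\\
 x_i\ot\bar x_j=g^{i-j}\oplus y,\qquad g\ot y=y,\qquad
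 y\ot y=\one\oplus g\oplus g^2\oplus2y.
\end{gather*}
The ratio $S_{g\lambda}/S_{\one\lambda}$ is $\omega^{\pm\deg\lambda}$, with a
sign fixed by convention. The ratio $S_{y\lambda}/S_{\one\lambda}$ is $3$ for
$\lambda=g^j$, is $-1$ for $\lambda=y$, and is $0$ otherwise.

Let $R\in[e^{\pi\ii/3},1/2,d]$ and put $k=d/2$. This is an integer, since
$d^2/2$ is. As $R$ has no opposite eigenvalues, $T_R$ is scalar by
Lemma~\ref{lem:ptr}. Thus the normalized matrix trace is a Markov trace on
the Hecke algebra.

The algebra $\End(x^{\ot m})$ is a quotient of the same Hecke algebra, and
its normalized trace is a Markov trace with the same parameter \cite{Wen}.
Markov traces are determined by their parameter \cite{Jon87}, and both traces
are faithful on their images. We obtain trace-preserving embeddings
$\End(x^{\ot m})\to\End(V^{\ot m})$ compatible with tensor products.

For $m\ge1$, call $(a,m)$ \emph{admissible} if $a$ is a direct sum of
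summands of $x^{\ot m}$. The pair $(\one,3)$ is admissible. So is $(a,m)$
whenever $m\ge4$ and $a$ has degree $m$ modulo $3$. For admissible pairs put
\[
 F_m(a)=\Hom(x^{\ot m},a)\ot_{\End(x^{\ot m})}V^{\ot m},
 \qquad\text{so that}\quad\dim F_m(a)=k^md_a.
\]
The identity $V^{\ot m}\ot V^{\ot m'}=V^{\ot(m+m')}$ induces natural
associative isomorphisms
\begin{equation}\label{eq:J}
 F_m(a)\ot F_{m'}(b)\cong F_{m+m'}(a\ot b),
\end{equation}
which we treat as identifications. Put $W=F_3(\one)$.

\subsection{Rotation and the Drinfeld center}

Fix $n=3N$ with $N\ge6$. If $(a,m)$ and $(b,n-m)$ are admissible, the flip of
vector spaces and \eqref{eq:J} give natural isomorphisms
$\beta^m_{a,b}:F_n(a\ot b)\to F_n(b\ot a)$. If $(a,m)$, $(a',m')$ and
$(b,n-m-m')$ are admissible, then
\begin{equation}\label{eq:cyc}
 \beta^{m+m'}_{a\ot a',b}=\beta^{m'}_{a',b\ot a}\,\beta^m_{a,a'\ot b}.
\end{equation}

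The natural automorphism $\pi=\beta^3_{\one,-}$ of $F_n$ acts on
$F_n(\one)=W^{\ot N}$ by moving the first factor to the end. By
\eqref{eq:cyc}, $\beta^{m+3}_{a,b}=\pi\beta^m_{a,b}=\beta^m_{a,b}\pi$. Choose
a polynomial $\kappa$ in $\pi$ with $\kappa^3=\pi$. Then
$\beta_{a,b}=\kappa^{-m}\beta^m_{a,b}$ does not depend on $m$. Taking
$m,m'\in\{4,5,6\}$ shows that these maps satisfy \eqref{eq:cyc} without
superscripts for all homogeneous objects of total degree $0$. Since
$\beta^{n-3}_{a,\one}=\pi^{-1}$, we have $\beta_{a,\one}=\pi^{-N}$.

Extend $F_n$ by zero to degrees $1$ and $2$, and write $F_n=\Hom(Z,-)$. By
rigidity, $\beta_{a,b}$ is a natural isomorphism
$\Hom(\bar a\ot Z,b)\to\Hom(Z\ot\bar a,b)$. By Yoneda's lemma and
\eqref{eq:cyc}, it comes from a half-braiding on $Z$. This is the standard
correspondence between categorical traces and central objects; see
\cite{FSS}. Thus $Z$ is an object of
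$\mathcal Z(\cC)\simeq\cC\boxtimes\cC^{\mathrm{rev}}$.

For $a$ of degree $0$, choose $\mathrm{coev}:\one\to\bar a\ot a$ and
$\mathrm{ev}:a\ot\bar a\to\one$ satisfying the zigzag identities, and put
\[
 L_a=F_n(\mathrm{ev})\,\beta_{\bar a,a}\,F_n(\mathrm{coev})
 \in\End(F_n(\one)).
\]
Consider a summand $\lambda\boxtimes\mu$ of $Z$. The full rotation
$\beta_{a,\one}$ acts on $\Hom(\lambda\ot\mu,a)$ by the twist
$(\theta_\lambda/\theta_\mu)^{\pm1}$. The operator $L_a$ inserts an $a$-loop
passing over one of the two strands and under the other. It therefore acts on
$\Hom(\lambda\ot\bar\lambda,\one)$ by $S_{a\lambda}/S_{\one\lambda}$, up to
an overall complex conjugation. Neither convention will matter.

The next lemma evaluates one contraction in two ways, like the two
transfer-matrix evaluations of a partition function on a torus.

\begin{lemma}\label{lem:torus}
For each $a$ of degree $0$ there is a matrix $\mathsf B_a$, independent of
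$N$, such that
\[
 \Tr L_a=\Tr\bigl(\beta_{a,\one}^{-1}\,|\,F_n(a)\bigr)=\Tr\mathsf B_a^N
 \qquad(N\ge6).
\]
\end{lemma}

\begin{proof}
For $M\ge2$ put $H_M=F_{3M}(a)$. Let
$c_{M,l}:H_M\ot W^{\ot l}\to W^{\ot l}\ot H_M$ be the identification of both
sides with $F_{3(M+l)}(a)$. It is the composite of $l$ copies of $c_{M,1}$.
Let $O_M\in\End(W^{\ot N})$ be obtained from $c_{M,N}$ by contracting its
$H_M$-input with its $H_M$-output.

Regard $F_n(\mathrm{coev})$ as a map $W^{\ot N}\to F_{n-6}(\bar a)\ot H_2$,
and $F_n(\mathrm{ev})$ as a map $H_2\ot F_{n-6}(\bar a)\to W^{\ot N}$. The
zigzag identity gives
\[
 c_{2,N}=(F_n(\mathrm{ev})\ot1)(1\ot F_n(\mathrm{coev})).
\]
Contracting $H_2$, and using $\pi^N=1$ on $W^{\ot N}$, we find
\[
 O_2=F_n(\mathrm{ev})\,\beta^{n-6}_{\bar a,a}\,F_n(\mathrm{coev})
 =L_a\pi^{-2}.
\]
The decomposition $H_{M+1}=H_M\ot W$ gives $O_{M+1}=O_M\pi^{-1}$. Hence
$O_N=L_a$.

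Now compute $\Tr O_N$ by contracting the $W$-indices first. On
$H_N=W\ot H_{N-1}$, the contraction of $c_{N,1}$ over $W$ is
$w\ot h\mapsto h\ot w$, which is $\pi$. Thus
$\Tr L_a=\Tr(\pi^N\,|\,F_n(a))$, and this is the first equality.

For the second, choose a basis $(w_i)$ of $W$ and write
$c_{2,1}(h\ot w_i)=\sum_jw_j\ot C^{ji}h$. With subscripts read modulo $N$,
\[
 \Tr L_a=\Tr(\pi^2O_2)=\sum_{j_1,\dots,j_N}
 \Tr\bigl(C^{j_Nj_{N+2}}\cdots C^{j_2j_4}C^{j_1j_3}\bigr).
\]
This equals $\Tr\mathsf B_a^N$ for
$\mathsf B_a(h\ot w_i\ot w_j)=\sum_lC^{il}h\ot w_j\ot w_l$.
\end{proof}

\subsection{The parity obstruction}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The external product of $R_{\mathrm Q}$ with the identity YBO on $\C^l$
realizes $d=4l$. Conversely, let $R\in[e^{\pi\ii/3},1/2,2k]$. We show that
$k$ is even.

The object underlying $Z$ has degree $0$. The table lists its possible
summands and names their multiplicities, summed over $i\in\Z/3\Z$.
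\[
\begin{array}{@{}cccc@{}}
\toprule
\text{summands}&\text{multiplicity}&\text{underlying object}&\text{twist}\\
\midrule
g^i\boxtimes g^{j-i}&A_j&g^j&1\\
g^i\boxtimes y,\ \ y\boxtimes g^i&B&y&-1\\
y\boxtimes y&C&\one\oplus g\oplus g^2\oplus2y&1\\
x_{i+j}\boxtimes\bar x_i&P_j&g^j\oplus y&\omega^j\\
\bar x_i\boxtimes x_{i+j}&Q_j&g^j\oplus y&\omega^{-j}\\
\bottomrule
\end{array}
\]
Put $D_j=P_j+Q_j$. The dimensions of $F_n(g^j)$ and $F_n(y)$ give
\begin{equation}\label{eq:dims}
 A_j+C+D_j=k^n,\qquad B+2C+D_0+D_1+D_2=3k^n.
\end{equation}
Take real parts in the first equality of Lemma~\ref{lem:torus}. For $a=g^j$
with $j=1,2$, we obtain $k^n-\frac32D_0=k^n-\frac32D_j$. Thus $D_j=D$ and
$A_j=A$ are independent of $j$, and \eqref{eq:dims} gives $B=3A+C$. For $a=y$
we obtain
\[
 3A-C=-B+2C+D_0-\tfrac12(D_1+D_2)=C-3A.
\]
Hence $C=3A$, and therefore
\[
 k^n=4A+P_0+Q_0,\qquad
 \Tr\mathsf B_g^N=\Tr L_g=4A+\omega^{\pm1}P_0+\omega^{\mp1}Q_0.
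\]
Suppose that $k$ is odd. Then exactly one of $P_0,Q_0$ is odd, so
\begin{equation}\label{eq:mod2}
 \Tr\mathsf B_g^N\equiv\omega\ \text{ or }\ \omega^2\pmod{2\Z[\omega]}
 \qquad\text{for every }N\ge6.
\end{equation}

The series $\sum_{N\ge6}\Tr(\mathsf B_g^N)z^N$ is a rational function with
Taylor coefficients in $\Z[\omega]$. Its poles are thus algebraic, and they
lie outside the open unit disc at every finite place. Hence the eigenvalues
of $\mathsf B_g$ are algebraic integers. Choose a prime $\mathfrak p$ above
$2$ in a number field containing them and $\omega$. Let $N\ge6$ be divisible
by the order of the multiplicative group of its residue field. Then
$\Tr\mathsf B_g^N$ is congruent to $0$ or $1$ modulo $\mathfrak p$. This
contradicts \eqref{eq:mod2}, because $z^2+z+1$ has no root in $\mathbb F_2$.
\end{proof}

Let $G_2$ and $G_3$ be the Gaussian YBOs in dimensions $2$ and $3$, and let
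$I_l$ be the identity YBO on $\C^l$.

\begin{cor}\label{cor:two}
A unitary YBO with exactly two eigenvalues is either a scalar multiple of an
involutive YBO, or is $\sim$-equivalent to $\lambda S\boxtimes I_l$ for some
$\lambda\in\mathrm U(1)$, $l\ge1$ and
$S\in\{G_2,G_3,G_3^{-1},R_{\mathrm Q}\}$.
\end{cor}

\begin{proof}
By \cite[Section~3]{Lec}, the Gaussian operators account for every
noninvolutive class except, up to scalars, the classes
$[e^{\pi\ii/3},1/2,d]$. Apply Theorem~\ref{thm:B} to these.
\end{proof}

The involutive classes were determined in \cite{LPW}, so the two-eigenvalue
classification is now complete.

\section{An operator that is not generated}\label{sec:five}

\subsection{Generated operators in prime dimension}

A presentation in the sense of \cite[Definition~6.1]{GR} consists of a local
tower of algebras, a realization of it on tensor powers, and a unitary
braid-compatible element. Realizations are understood to send local copies to
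local copies, which is what makes the generated operators YBOs.

The initial towers are the twisted group-algebra towers and the braid-image
towers of monomial and group-type YBOs. Three operations are allowed:
levelwise tensor products, passage to the braid-image tower of a direct sum
$S'\boxplus S''$, and internal orthogonal sums. The direct sum acts by the
flip on the mixed summands. An internal sum changes the distinguished element
but keeps the tower and its realization.

\begin{lemma}\label{lem:prime}
A generated operator in prime dimension is either
\begin{enumerate}[label=\textup{(\roman*)}]
\item the realization of a unitary braid-compatible element of a twisted
group-algebra tower, or
\item a polynomial in a unitary YBO $S$ that is monomial, of group type, or a
direct sum of two YBOs on nonzero spaces.
\end{enumerate}
\end{lemma}

\begin{proof}
By induction, the realized tower is a tensor product of twisted group-algebra
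towers and of braid-image towers of operators $S$ as in (ii). In prime
dimension, all factors but one are realized on one-dimensional spaces. Apply
the corresponding characters to the distinguished element. The result is a
unitary braid-compatible element of the remaining factor with the same
realization.
\end{proof}

\begin{lemma}\label{lem:eigen}
Let $S$ be a monomial or group-type unitary YBO on $V$. Then $V$ is spanned
by vectors $v_1$ that extend to sequences $v_1,v_2,\dots$ of nonzero vectors
with $S(v_l\ot v_{l+1})\in\C\,v_l\ot v_{l+1}$ for all $l$.
\end{lemma}

\begin{proof}
In the group-type case, $V=\bigoplus V_h$ with $hV_h=V_h$ and
$S(v\ot w)=hw\ot v$ for $v\in V_h$. Each such $h$ is unitary because $S$ is.
Take constant sequences of eigenvectors of $h$ in $V_h$.

In the monomial case, let $r$ be the underlying set-theoretic solution and
$P$ its permutation matrix. The $(x',x)$-entry of $T_P$ counts the $y$ with
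$r(x,y)=(x',y)$. Partition the index set into the connected components of the
graph of nonzero entries of $T_P$. Both $T_P$ and $T_P^*$ are natural for $P$
and have nonnegative entries. Hence, on a product $C\times C'$ of components,
$r(x,y)=(\lambda y,\varrho x)$, where each of $\lambda$ and $\varrho$ maps
into a single component.

Write $C\to C'$ if $r$ preserves $C\times C'$. In that case
$\lambda:C'\to C$ and $\varrho:C\to C'$ are bijections. Since
$T_P=\Tr_2P=\Tr_1P$ is invertible, every component has a successor and a
predecessor.

Suppose that $C_0\to C\to C'$, with maps $\lambda_0,\varrho_0$ for the first
pair. The middle coordinate of the braid relation on $C_0\times C\times C'$
gives $\lambda\varrho=\varrho_0\lambda_0$. The permutation $\lambda\varrho$
of $C$ is therefore independent of $C'$. Moreover, $r(x,y)=(x',y)$ forces
$x'=\lambda\varrho x$. By connectedness this permutation is a single cycle.
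Thus $T_S$ acts on the span $V_C$ of $C$ as a weighted cyclic permutation. It
is invertible by Lemma~\ref{lem:ptr}, so it has simple spectrum on $V_C$.

If $C\to C'$, then $S$ preserves $V_C\ot V_{C'}$ and exchanges $T_S\ot I$
with $I\ot T_S$. Hence $T_S$ has the same eigenvalues on $V_C$ and $V_{C'}$,
and $S$ preserves the tensor product of two eigenlines with equal
eigenvalues. Choose a chain $C_1\to C_2\to\cdots$ and eigenvectors
$v_l\in V_{C_l}$ with a common eigenvalue. Both $C_1$ and the eigenvalue are
arbitrary.
\end{proof}

\subsection{The operator}

Let $X,Z$ be the shift and clock matrices on $V_1=\C^3$, with
$ZX=\omega XZ$. Let $V_2$ have orthonormal basis $f_1,f_{-1}$. The unitary
$U=ZX^{-1}\ot XZ$ satisfies $U^3=I$. Put
\[
 p=\tfrac13(I+\omega U+\omega^2U^2),\qquad G=I+(\omega^2-1)p,\qquad
 \alpha=e^{2\pi\ii/5},\qquad\gamma=e^{2\pi\ii/7}.
\]
For $v,w\in V_1$ and $a,b\in\{\pm1\}$, define $R$ on
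$V=V_1\oplus V_2$ by
\begin{align*}
 R(v\ot w)&=\alpha\,G(v\ot w),& R(v\ot f_a)&=f_{-a}\ot X^av,\\
 R(f_a\ot v)&=Z^av\ot f_a,& R(f_a\ot f_b)&=\gamma\,\omega^{-ab}f_b\ot f_a.
\end{align*}

\begin{prop}\label{prop:five}
The operator $R$ is a unitary YBO with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Its eigenvalues, with multiplicities in parentheses, are
\[
 \alpha\ (6),\quad\alpha\omega^2\ (3),\quad
 \ii^j\omega^2\ (3\text{ for each }0\le j\le3),\quad
 \gamma\omega^2\ (2),\quad\pm\gamma\omega\ (1\text{ each}).
\]
\item The operator $T_R$ is $\alpha(2+\omega^2)$ on $V_1$ and
$\gamma\omega^2$ on $V_2$.
\item The operators $R_1,\dots,R_4$ on $V^{\ot5}$ have no common eigenvector
with eigenvalues in $\{\alpha,\alpha\omega^2\}$.
\end{enumerate}
\end{prop}

\begin{proof}
Unitarity is clear. Adjacent copies of $U$ commute up to a primitive cube
root of unity, so $p_ip_{i\pm1}p_i=\frac13p_i$. This gives the braid relation
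for $G$, which is a qutrit Gaussian solution. On the three summands of
$V^{\ot3}$ with one factor $V_2$, the braid relation reads
\[
 [G,Z^a\ot Z^a]=0,\qquad[G,X^{-a}\ot X^a]=0,\qquad
 G(X\ot Z^{-1})^a=(Z\ot X)^aG.
\]
The first two identities already hold for $U$. For the third, put
$H=X\ot Z^{-1}$. Then $Z\ot X=UH$ and $HUH^{-1}=\omega U$. Also $G=h(U)$,
where $h(1)=h(\omega)=1$ and $h(\omega^2)=\omega^2$. The identity follows
from $h(z)=zh(\omega z)$.

On $f_a\ot v\ot f_b$ the braid relation reads
$\omega^{-ab}X^bZ^a=\omega^{ab}Z^aX^b$, which holds because $\omega^3=1$. On
the remaining three summands it is immediate.

On the mixed part of $V\ot V$, the operator $R$ cyclically permutes the four
spaces $V_1\ot f_{\pm1}$ and $f_{\pm1}\ot V_1$, and $R^4=\omega^2$ there.
Together with $\Tr_2p=I$, this gives (i) and (ii).

A vector as in (iii) would lie in $V_1^{\ot5}$ and be a common eigenvector of
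$p_1,\dots,p_4$. The relation $p_ip_{i\pm1}p_i=\frac13p_i$ forces all four
eigenvalues to be zero. By the Jones--Wenzl recursion \cite{Jon83}, the
normalized dimensions $J_l$ of the common kernel of the $p_i$ on
$V_1^{\ot l}$ satisfy $J_0=J_1=1$ and $J_{l+1}=J_l-\frac13J_{l-1}$ as long as
$J_l\ne0$. Thus $J_2,\dots,J_5$ equal $\frac23,\frac13,\frac19,0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The alternatives of Lemma~\ref{lem:prime} are stable under unit scalars. It
suffices to show that no $R'\sim R$ satisfies either of them. By
Lemma~\ref{lem:ptr}, $T_{R'}$ has the same eigenvalues and multiplicities as
$T_R$. In particular it is not scalar, and so
\begin{equation}\label{eq:strict}
 \tr(R_1'^*R_2')>|\tr R'|^2.
\end{equation}

Suppose first that $R'$ realizes an element $r=\sum_hf(h)U^h$ of a twisted
group-algebra tower. The fifth algebra of the tower is a twisted group
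algebra of an abelian group. Its center-valued trace $E$ deletes the
noncentral monomials. Conjugacy of braids gives $E(r_1)=E(r_2)$ and
$E(r_1^*r_2)=E(r_3^*r_4)$. In each equality the two sides involve disjoint
positions, so they are the scalars $f(0)$ and $|f(0)|^2$, respectively. Every
trace factors through $E$, which contradicts \eqref{eq:strict}.

Suppose next that $R'$ is a polynomial in a direct sum of dimensions
$d_1+d_2=5$. The direct sum has the eigenvalues $1$ and $-1$, each with
multiplicity at least $d_1d_2\ge4$. Then $R'$ has two eigenvalues of
multiplicity at least $4$, or one of multiplicity at least $8$. This
contradicts Proposition~\ref{prop:five}(i).

Finally, suppose that $R'$ is a polynomial in a monomial or group-type YBO
$S$. Let $e$ be the rank-$3$ spectral projection of $T_{R'}$. The range of
$e\ot e$ is invariant under $R'$, and the trace of $R'$ on it is
$6\alpha+3\alpha\omega^2$. The numbers $1,\alpha,\gamma$ are linearly
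independent over $\Q(\ii,\omega)$. Hence $e\ot e$ is the spectral projection
of $R'$ for $\{\alpha,\alpha\omega^2\}$.

In particular $e\ot e$ is a polynomial in $S$, and the braid relation gives
\[
 e\ot\bigl(S^{\pm1}(e\ot I)S^{\mp1}\bigr)
 =\bigl(S^{\mp1}(I\ot e)S^{\pm1}\bigr)\ot e.
\]
Thus the rank-$15$ projection $S^{\pm1}(e\ot I)S^{\mp1}$ has the form
$e'\ot e$, which forces $e'=I$. So $e$ is natural for $S$.

Choose a sequence as in Lemma~\ref{lem:eigen} with $ev_1\ne0$. By naturality,
$ev_l\ne0$ for all $l$, and $ev_1\ot\cdots\ot ev_5$ is a common eigenvector
of $S_1,\dots,S_4$. It is then a common eigenvector of $R_1',\dots,R_4'$ with
eigenvalues in $\{\alpha,\alpha\omega^2\}$. Since $R'\sim R$, this
contradicts Proposition~\ref{prop:five}(iii).
\end{proof}

\section{Conclusion and outlook}\label{sec:end}

Up to phases and multiplicities, every unitary YBO comes from a weakly
integral unitary braided fusion category. Theorem~\ref{thm:B} shows that the
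multiplicities obey constraints beyond integrality, and Theorem~\ref{thm:C}
shows that the operations of \cite{GR} do not produce all the ways in which
two solutions can braid with each other.

Conjecture~\ref{conj:im} remains open. By Corollary~\ref{cor:F}, what is
missing is the implication from weak integrality to Property F for unitary
categories. The opposite implication is proved for these categories in
\cite{LiRuan}. A counterexample to Conjecture~\ref{conj:im} would now produce
a weakly integral fusion category that is not weakly group-theoretical, and
so would answer a question of \cite{ENO}.

Two further problems are suggested by the proofs. The first is to determine
the local dimensions of the localizations of an arbitrary weakly integral
object. The second is to decide Conjecture~\ref{conj:gen}, up to $\sim$, for
operators with scalar partial trace, a case that our counterexample does not
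cover.

\end{document}
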